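\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{rmk}[lemma]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\im}{\operatorname{Im}}
\numberwithin{equation}{section}

\begin{document}
\title{Quantum diffusion in a three-dimensional orbital model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the block Anderson model on $\mathbb Z^3$ whose matrix potential is rotation invariant and has Cauchy eigenvalues. The coupling and the (large) number of orbitals are kept fixed, and the time tends to infinity. We prove that the position of the particle obeys a central limit theorem, with a positive and finite diffusion constant depending on the energy, and that the mean square displacement is asymptotically linear in time. The diffusion constant is given by the Kubo--Greenwood formula, and tends to its Drude value as the number of orbitals grows.
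\end{abstract}

\section{Statement of results}

Orbital models were introduced by Wegner \cite{W} to describe a particle with $N\gg1$ internal states in a disordered medium. Peled, Schenker, Shamis and Sodin \cite{PSSS} proved localisation when the coupling is below $cN^{-1/2}$, and asked what happens above this threshold. In three dimensions one expects more than delocalisation: at long times the particle should spread according to the heat equation. We prove this for a nearest-neighbour model with fixed, time-independent disorder.

The Hamiltonian acts in $\ell_2(\mathbb Z^3\to\mathbb C^N)$ by
\begin{equation}\label{model}
(H\psi)(x)=V(x)\psi(x)+g\sum_{y\sim x}(\psi(x)-\psi(y)),\qquad
V(x)=O_x\operatorname{diag}(v_{x,j})_{j=1}^NO_x^T .
\end{equation}
Here $g>0$, the $O_x$ are Haar orthogonal matrices, the $v_{x,j}$ are standard Cauchy variables, and all of these are independent. This is the orthogonal block Anderson model of \cite{PSSS}, with the GOE replaced by another invariant ensemble. Let $G_0=(-g\Delta-E-i)^{-1}$ on $\ell_2(\mathbb Z^3)$. By Lloyd's formula \cite{Ll}, the density of states is $\nu(E)=\pi^{-1}\im G_0(0,0)>0$.

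\paragraph{Quantum diffusion}
Start the particle at the origin and filter its energy by a real function $\phi$. The mean distribution of its position at time $t$ is
\[
\mathsf P_t(x)=N^{-1}\,\E\,\big\|(e^{-itH}\phi(H))(x,0)\big\|_\HS^2 .
\]

\begin{thm}\label{t1}
For every $g>0$ and every bounded open interval $I$ there are $N_0$ and $c>0$ with the following property. For each $N\ge N_0$ there is a measurable $D:I\to[c,1/c]$ such that, for all real $\phi\in C_c^\infty(I)$ and all $\theta\in\mathbb R^3$,
\begin{align}
\lim_{t\to\infty}\sum_x e^{i\theta\cdot x/\sqrt t}\,\mathsf P_t(x)&=\int e^{-D(E)|\theta|^2}\phi(E)^2\nu(E)\,dE,\label{clt}\\
\lim_{t\to\infty}\frac1t\sum_x|x|^2\,\mathsf P_t(x)&=6\int D(E)\phi(E)^2\nu(E)\,dE .\label{msd}
\end{align}
\end{thm}

No average over time is taken, and neither $N$ nor $g$ varies with $t$.

\paragraph{The diffusion constant}
Theorem~\ref{t1} follows from a statement at a single energy.

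\begin{thm}\label{t2}
In the same setting, let $G=(H-E-i\eta)^{-1}$. For almost every $E\in I$ and all $\theta$,
\begin{align}
\lim_{\eta\to+0}\frac{\eta}{\pi N}\sum_xe^{i\sqrt\eta\,\theta\cdot x}\,\E\|G(x,0)\|_\HS^2&=\frac{2\nu(E)}{2+D(E)|\theta|^2},\label{prof}\\
\lim_{\eta\to+0}\frac{\eta^2}{\pi N}\sum_xx_1^2\,\E\|G(x,0)\|_\HS^2&=\nu(E)D(E).\label{kubo}
\end{align}
The quantity under the limit in \eqref{kubo} is bounded uniformly in $E\in I$ and small $\eta$. Moreover,
\[
D(E)=\big(1+O(N^{-1/100})\big)\,\frac{\sum_xx_1^2|G_0(x,0)|^2}{\im G_0(0,0)} .
\]
\end{thm}

Let us compare with earlier work. For the Anderson model, diffusion was proved by Erd\H os, Salmhofer and Yau \cite{ESY} and by Black, Drogin and Hern\'andez \cite{BDH}. For band and block models it was proved by Erd\H os and Knowles \cite{EK}, Dubova, Yang, Yau and Yin \cite{DYYY}, and Fu \cite{Fu}, among others. In all these works the time is limited in terms of the disorder strength or the block size. Diffusion at all times is known in the presence of time-dependent noise \cite{KS,FSch}, and quasi-diffusion is known for a supersymmetric $\sigma$-model \cite{DSZ}. The recent preprint \cite{OA3} obtains absolutely continuous spectrum for the weakly disordered Anderson model in $d\ge3$, and expressly leaves open the diffusion problem, Problem 3 in Simon's list \cite{Si}. Formula \eqref{msd} solves the counterpart of that problem for \eqref{model} and energy-filtered states.

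The proof replaces the potential by absorption on a sparser and sparser set of orbitals, and compares the squared scattering amplitudes with an electrical network. Several ideas are borrowed. Closing absorbing ports with Cauchy values, and the resulting monotonicity of the energy, appear in \cite{OA2}. From \cite{OA3} we take the transport of the network through successive revelations of the disorder, and the plan of postponing bad regions and clearing them later by exposing a few neighbouring sites. The matrix martingale in Section~\ref{s3} is modelled on that of Kyng and Sachdeva \cite{KySa}. No result of these three papers is assumed. The main new point is a two-sided induction in which the network is homogenised at every scale, so that its distance from the ideal diffusive network tends to zero.

\section{Proof of the theorems}\label{s2}

We fix a small number $\gamma$ and a large number $K$, and take $N$ large last. Constants $C,c$ may depend on $g,I,\gamma,K$, but not on $E\in I$. At each scale there is a large parameter $w\ge N^{1/3}$, and $\lambda=\log^2w$. We write $X\lesssim Y$ for $X\le Cw^{C_0\gamma}Y$, where $C_0$ is numerical; $\gamma$ is so small that always $C_0\gamma<10^{-3}$. A quantity is \emph{negligible} if it is $O(w^{-A})$ for every $A$. An event is \emph{likely} if it fails with probability $O(w^{-10K})$. Unless marked otherwise, distances between sites are in the maximum norm. For a symmetric matrix $A$, we put $A(f)=\langle f,Af\rangle$ and denote by $A^U$ its Schur complement onto $U$.

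\paragraph{Open orbitals}
An \emph{orbital} $\alpha=(x,j)$ is the vector $O_xe_j$ at the site $x$. In this basis $H=H_0+\operatorname{diag}(v_\alpha)$, with $H_0$ real, bounded and nearest-neighbour. A \emph{state} is a random set of \emph{open} orbitals together with a $\sigma$-algebra. The latter determines this set, the $O_x$, and the potentials of the other (\emph{closed}) orbitals; conditionally on it, the potentials of the open orbitals are still independent Cauchy variables.

Given a state and a cube, let $G$ be the resolvent at $E+i\eta$ of the restriction of $H$ to the cube, with $v_\alpha$ replaced by $-i$ at open orbitals. By analyticity, $G$ is the conditional expectation of the true resolvent. Subharmonicity and the a priori bound of \cite{AM} give
\begin{equation}\label{weg}
\E|G_{\alpha\beta}|^{1/2}\le C,\qquad \E\im G_{\alpha\alpha}\le1 .
\end{equation}

Attach a \emph{port} with vector $e_\alpha$ to each open orbital, and an \emph{$\eta$-port} with vector $\sqrt\eta\,e_\alpha$ to every orbital. If $Y$ has these columns, then $S=1+2iY^TGY$ is symmetric and, by the Ward identity, unitary. Put
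\[
p_{ab}=|S_{ab}|^2\mathbf 1_{a\ne b},\qquad \tau_a=\sum_bp_{ab}=1-|S_{aa}|^2,\qquad \cL=\operatorname{diag}(\tau)-p .
\]
Thus $\cL$ is the Laplacian of a network with conductances $p$. We call $\tau_a$ the \emph{weight} of $a$, and $\sum_{b\in U}p_{ab}$ its \emph{flux} into $U$.

The variables $\zeta_c=(v_c+i)/(v_c-i)$ are uniform on the circle. By the resolvent identity, closing a set $Z$ of open orbitals gives
\begin{equation}\label{close}
G'=G+2iG_{\cdot Z}\Xi G_{Z\cdot},\qquad S'=S+S_{\cdot Z}\Xi S_{Z\cdot},\qquad \Xi=(\zeta^{-1}-S_{ZZ})^{-1}.
\end{equation}
For $Z=\{c\}$ we write $\xi$ for $\Xi$. Then $\E\xi=0$, $\E|\xi|^2=1/\tau_c$ and $|\xi|\le2/\tau_c$. In particular the entries of $S$ are martingales.

\begin{lemma}\label{alg}
For a real function $f$ on the ports let $X=SfS^*-f$, so that $X_{aa}=-(\cL f)_a$ and $\sum_a|X_{ca}|^2=\sum_bp_{cb}(f_b-f_c)^2$. After $c$ is closed,
\begin{equation}\label{X}
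X'_{aa}=X_{aa}+2\operatorname{Re}(\xi S_{ac}X_{ca})+|\xi|^2p_{ac}X_{cc}.
\end{equation}
Hence $\cL'$ is the Schur complement of $\cL$ plus a symmetric matrix $\Delta_c$ of mean zero. If $f_c$ is chosen so that $(\cL f)_c=0$, then $(\Delta_cf)_a=-2\operatorname{Re}(\xi S_{ac}X_{ca})$. In particular, $\cL(f)$ is a supermartingale.
\end{lemma}
\begin{proof}
Let $U$ be the block row $(1,\ \xi S_{\cdot c})$. Then $US=(S',\ \bar\zeta_c\xi S_{\cdot c})$, whence $X'=UXU^*$. This is \eqref{X}, and the rest follows.
\end{proof}

\paragraph{Reference networks}
Let $m_0=N^{-1/3}$, and define
\[
w_k=(Nm_k)^{1/2},\qquad \ell_k=m_kw_k,\qquad r_k=\ell_kw_k^\gamma,\qquad R_k=\ell_kw_k^{2\gamma},\qquad \delta_k=w_k^{-0.04}.
\]
Here $m_{k+1}$ is the odd multiple of $m_k$ (for $k=0$, the odd integer) nearest to $m_kw_k^{1.1}$. We usually omit the index $k$ and mark level $k+1$ by a prime. Thus
\[
w'\asymp w^{1.55},\qquad m'\asymp\ell w^{0.1},\qquad (\ell'/\ell)^2=(m'/m)^3 .
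\]
The \emph{cells} of level $k\ge1$ are the cubes of side $m$ centred on $m\mathbb Z^3$, and each carries one vertex, placed at its centre. The cells of level $0$ are the sites, and each carries $N$ vertices. A cube of side $\ell$ contains about $w^3$ vertices.

For $k\ge1$, a conductivity $\sigma\asymp N$ and weights $\tau\in[c,1]$, put $\mathsf D=-\sigma m\Delta$, with $\Delta$ the Laplacian of the lattice of cells, and
\begin{equation}\label{ref}
\bar L=(\tau^{-1}+\mathsf D^{-1})^{-1}=\tau-\tau(\tau+\mathsf D)^{-1}\tau=\mathsf D-\mathsf D(\tau+\mathsf D)^{-1}\mathsf D .
\end{equation}
For $k=0$, let $s(x)=(1+2iG_0)(x,0)$, and let $\bar L$ have conductance $|s(x-y)|^2/N$ between any two vertices at sites $x\neq y$. Its weight is $1-|s(0)|^2$, and we denote the minimum over $\bar I$ by $\tau_*>0$. Its conductivity is $\sigma_0=\frac N2\sum x_1^2|s(x)|^2$. The equation for $G_0$ shows that $s(e_1)\neq0$.

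In both cases $\bar L=\tau-\bar p$ is a network Laplacian. Its conductances decay exponentially on the scale $\ell$, and are at least $cw^{-3}$ at distances in $(0,\ell]$. Also $\bar L^{-1}=\tau^{-1}+\Gamma$, where, by the standard Green function asymptotics \cite{LL},
\begin{equation}\label{gam}
0\le\Gamma_{ab}\le\frac C{N(|a-b|+m)},\qquad \Gamma_{ab}=\frac1{4\pi\sigma|a-b|_2}+O\Big(\frac{\max(m,1)}{N|a-b|^2}\Big).
\end{equation}
We use three consequences.
\begin{itemize}
\item[(R1)] $\bar L^{-1}(\mu)\le C\|\mu\|_2^2+Cw^{-2}\|\mu\|_1^2$. The entries of $\Gamma$ exceeding $w^{-3+\gamma}$ have row sums at most $Cw^{-2\gamma}$.
\item[(R2)] The Poincar\'e inequality holds on cubes of side $\rho\ge2\ell$ with constant $C(\rho/\ell)^2$. Hence $\|f\|_2^2\le C(\rho/\ell)^2\bar L(f)+Cw^{-3}(\ell/\rho)^3\|f\|_1^2$.
\item[(R3)] If $f$ vanishes at a vertex of every cell of the next level, then $\bar L(f)\ge c(\ell/\ell')^2\|f\|_2^2$.
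\end{itemize}
For (R3), chain the Poincar\'e inequality over dyadic cubes around that vertex. This bounds the squared mean of $f$ over the cell by $C$ times the local energy.

We also use the Carne--Varopoulos bound \cite{LP}. A symmetric sub-Markov chain whose jumps exceed $\rho$ with negligible probability moves further than $\lambda\rho\sqrt n$ in $n\le w^C$ steps with negligible probability. Therefore:
\begin{itemize}
\item[(W)] If such a chain is killed with spectral gap $c(\ell/\ell')^2$, it travels further than $\lambda^2\rho\,\ell'/\ell$ with negligible probability.
\end{itemize}

\paragraph{The hierarchy}
We define a state for each level. Its open orbitals are the \emph{terminals}, identified with vertices of the reference network, and some \emph{frozen} orbitals. At level $0$ every orbital is a terminal. For a terminal $a$, let $h_a$ be its flux into the ports that are not terminals.

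A cell is \emph{regular} if, in the concentric cube of radius $r$, we have $|G_{\alpha\beta}|\le w^{-20}$ for $\alpha$ in the cell and $\beta$ on the boundary. Let $Q_j$ be the concentric cube of radius $jR$; we call $Q_{10}$ the \emph{patch}. The cell is \emph{good} if the following hold, with $G$ and $S$ computed in the patch.
\begin{itemize}
\item[(G1)] Every cell meeting $Q_9$ is regular and contains a terminal, and $\|G\|\le\exp(w^{\gamma/2})$.
\item[(G2)] For terminals $a,b\in Q_5$: \ $\tau_a\ge\tau_*-\sum_{i\le k}w_i^{-1/2}$, \ $p_{ab}\le w^{-1.9}$, \ $h_a\le\delta$.
\item[(G3)] The restriction of $\cL-\bar L$ to the terminals in $Q_4$ has norm at most $\delta$. For $k\ge1$, $\bar L$ has conductivity $\sigma_k$, the actual weights in $Q_5$, and weight $1$ elsewhere.
\end{itemize}
Otherwise it is \emph{bad}. It is \emph{blemished} if it is bad, or its patch contains a frozen orbital, or one of its terminals has $h_a>w^{-10}$. We define
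\begin{equation}\label{sig}
\sigma_{k+1}=\frac1{2|\text{cell}|}\,\E\Big[\mathbf 1_{\rm good}\sum_{a\in\text{cell}}\ \sum_{b\in Q_2}p_{ab}(a_1-b_1)^2\Big],
\end{equation}
the sums being over terminals.

The next level is obtained as follows. A terminal is \emph{admissible} if there is no blemished cell within distance $m'w^{-\gamma}$. In each new cell, select the central terminal (for $k=0$, the orbital $j=1$ at the centre) if it is admissible. If not, select uniformly an admissible terminal in the concentric cube of side $m'/2$, if there is one. The selected orbitals are the new terminals. The terminals of bad cells become frozen: they stay open at levels $k+1,\dots,k+16$, and are then closed. All other terminals are closed.

These decisions use only closed potentials and auxiliary randomness, so each level is a state. Its law is invariant under shifts by cells and under the cubic group. Data attached to cells at mutual distances at least $100R$ are independent.

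\begin{prop}\label{ind}
If $\eta\le w_k^{-50}$, then a cell of level $k$ is bad with probability at most $w_k^{-K}$ and blemished with probability at most $w_k^{-20}$. Moreover, $|\sigma_{k+1}/\sigma_k-1|\le w_k^{-0.03}$.
\end{prop}

The proof is deferred to Section~\ref{s4}. We record two properties of good cells. They concern cubes of side at most $w^C$ in which $\|G\|\le\exp(w^{\gamma/2})$. By \eqref{weg} this bound fails with negligible probability, and we assume it tacitly.

\begin{lemma}\label{decay}
(a) If all cells within distance $R$ of $\alpha$ are regular and at distance at least $R$ from the boundary, then $G_{\alpha\beta}$ is negligible for $|\alpha-\beta|\ge R$. In particular, the rows of $S$ in $Q_5$ of a good cell change negligibly when the patch is replaced by a larger cube.

(b) If the irregular cells are covered by boundedly many cubes of side $CR$, then $G_{\alpha\beta}$ is negligible whenever $\alpha$ is at distance at least $C'R$ from $\beta$ and from the boundary.
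\end{lemma}
\begin{proof}
On a regular cell, a solution of the homogeneous equation is at most half its maximum within distance $r+2m+1$. Iterate this $cw^\gamma$ times. The second claim in (a) follows from the resolvent identity. For (b), take a cube around $\alpha$ of radius less than $(C'-2)R$ whose boundary is at distance $2R$ from all irregular cells, and let $\chi$ be its indicator. Then $G_{\alpha\beta}=\pm(G[\chi,H_0]G)_{\alpha\beta}$, and (a) applies to the last factor.
\end{proof}

\begin{lemma}\label{form}
Let $f,u$ be supported on terminals of good cells whose patches lie in the cube. Let $\bar L$ have the actual weights within distance $5R$ of these cells. Then
\[
|\langle f,(\cL-h-\bar L)u\rangle|\lesssim\delta\,\bar L(f)^{1/2}\bar L(u)^{1/2}.
\]
\end{lemma}
\begin{proof}
Near the supports, $\Theta=\cL-h-\bar L$ is symmetric, has zero row sums and range $R$, and has norm at most $2\delta$ on cubes of radius $4R$, all up to negligible errors. Partition space into cubes $y$ of side $R$ and write $f=f^\circ+\sum f_y\mathbf 1_y$, with $f_y$ the mean over $y$; likewise for $u$. By (R2),
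\[
\|f^\circ\|_2^2+w^3\sum_{y\sim y'}(f_y-f_{y'})^2\lesssim\bar L(f).
\]
The terms containing $f^\circ$ are bounded by writing $\langle f^\circ,\Theta u\rangle=\sum_y\langle f^\circ\mathbf 1_y,\Theta(u-u_y)\rangle$, and symmetrically for $u^\circ$. What remains is $-\frac12\sum(f_y-f_{y'})(u_y-u_{y'})\langle\mathbf 1_y,\Theta\mathbf 1_{y'}\rangle$, and $|\langle\mathbf 1_y,\Theta\mathbf 1_{y'}\rangle|\lesssim\delta w^3$. Negligible errors are absorbed because $\|f\|_2^2\le w^C\bar L(f)$, by (R1).
\end{proof}

The next proposition, proved in Section~\ref{s3}, says that closing orbitals acts on the network almost like classical elimination.

\begin{prop}\label{main}
Consider a state in a cube of side at most $w^C$. Let $T=T'\sqcup Z$ be a set of open terminals, and let $L$ be the restriction of $\cL$ to $T$. Suppose that on $T$
\begin{equation}\label{hyp}
\tau_a\ge\tau_*/4,\qquad p_{ab}\le w^{-1.89},\qquad (1-w^{-0.03})\tilde L\le L\le(1+w^{-0.03})\tilde L .
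\end{equation}
Here $\tilde L=\bar L_{TT}+h$ for some $0\le h\le2\delta$, and the weights of $\bar L$ are within $w^{-0.8}$ of $\tau$. Close $Z$, and mark the result by a prime. Then it is likely that:
\begin{itemize}
\item[(a)] $|\tau_a'-\tau_a|\le w^{-0.8}$ on $T'$, and $\|L'-L^{T'}\|\le w^{-0.9}$.
\item[(b)] $p'_{ab}\lesssim w^{-3}+\sum_{i\le C}(p_{TT}^i)_{ab}$ for $a\ne b$ in $T'$.
\item[(c)] If $u=1$ on $T'$ and $Lu=0$ on $Z$, then on $T'$ we have $|L'1-Lu|\lesssim w^{-0.9}+w^{-2.445}|T'|^{1/2}$.
\item[(d)] The entries of $\Xi$ in \eqref{close} are bounded by $C$. Suppose also that $p_{TT}$ is negligible beyond distance $CR$, and that every cell of the next level has a vertex outside $Z$. Then, for any prescribed $A$, $|\Xi_{ab}|\le w^{-A}$ whenever $|a-b|\ge\ell'w^\gamma$.
\end{itemize}
Finally, if $T'=\varnothing$ and $f$ is a function on the ports with $|f|\le1$, then up to a negligible error
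\begin{equation}\label{low}
\cL(f)\ge\E\,\cL'(f)\ge(1-w^{-1})\cL(f)-4L^{-1}(\mathbf 1_T\cL f).
\end{equation}
\end{prop}

\begin{proof}[Proof of Theorem~\ref{t2}]
Given $\eta$, let $k$ be the largest level with $\eta\le w_k^{-50}$. Let $\Lambda$ be the cube of side $\eta^{-5}$ centred at $0$. For $K$ large, with probability $1-O(\eta^{100})$ all cells near $\Lambda$ are good and none contains a frozen orbital. By the Combes--Thomas bound, the complementary event contributes to none of the limits below. Let $T$ be the set of terminals at distance at least $w^\gamma R$ from $\partial\Lambda$. By Lemma~\ref{form}, hypothesis \eqref{hyp} holds.

\smallskip\noindent\emph{Step 1: the conductivity.}
In finite volume $G$ almost surely has a limit as $\eta\to0$: a null vector at $\eta=0$ vanishes on the open orbitals, so it is an eigenvector of the true restriction with eigenvalue $E$. Each threshold in the definition of the hierarchy can be altered slightly without affecting any estimate. We choose them, level by level, not to be atoms of the corresponding variables at $\eta=0$. Then every $\sigma_i$ converges as $\eta\to0$. By Proposition~\ref{ind}, both $\sigma_k$ and $\sigma_{k+1}$ converge, for our $k=k(\eta)$, to a limit $\sigma=\sigma_0(1+O(N^{-1/100}))$. Put $D=\sigma/(2\pi N\nu)$. This gives the last assertion of the theorem.

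\smallskip\noindent\emph{Step 2: uniform integrability.}
In this step $G$ is the true resolvent on $\mathbb Z^3$. Write $G_{oo}=(v_o-\Sigma)^{-1}$ for the orbital $o=(0,1)$. By Proposition~\ref{ind}, with probability at least $1/2$ the orbital $o$ is a terminal at all levels up to $k$. Apply Proposition~\ref{main}(a) with $T'=\{o\}$. The boundary of $\Lambda$ has a vanishing effect, by the Combes--Thomas bound. Since the final weight of $o$ is $4\im\Sigma/|\Sigma+i|^2$, we find that $\Sigma$ lies in a fixed compact subset of the upper half-plane with probability at least $1/3$. Hence $\im G_{oo}(E+i0)>0$ with positive probability, for almost every $E$.

This probability is one, by an argument in the spirit of \cite{JL}. For orbitals $\alpha,\beta$ at adjacent sites, the corresponding $2\times2$ block of $G$ is $(\operatorname{diag}(v_\alpha,v_\beta)-M)^{-1}$. The matrix $M$ does not depend on $v_\alpha,v_\beta$, and $\im M\ge0$. The function $M_{12}$ tends to $-(H_0)_{\alpha\beta}\neq0$ at $i\infty$, so its boundary values are almost everywhere non-zero. The imaginary part of the block is $G(\im M)G^*$. Thus the events $\{\im G_{\alpha\alpha}(E+i0)>0\}$ and $\{\im G_{\beta\beta}(E+i0)>0\}$ both coincide almost surely with $\{\im M\ne0\}$. The event is therefore invariant under translations, and ergodicity applies.

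Averaging over $v_o$ now gives $\E\im G_{oo}(E+i\eta)=\E\im(-i-\Sigma)^{-1}$, also at $\eta=+0$. By bounded convergence and Scheff\'e's lemma, $\im G_{oo}(E+i\eta)$ converges in $L^1$, and its mean tends to $\pi\nu$.

\smallskip\noindent\emph{Step 3: the absorption rate.}
Now let $G$ be the resolvent in the state of level $k$. It is a conditional expectation, so the variables $\im G_{\beta\beta}$ are uniformly integrable as $\eta\to0$. The Ward identity reads
\[
\im G_{\beta\beta}=\sum_{a\text{ open}}|G_{\beta a}|^2+\eta\sum_\alpha|G_{\beta\alpha}|^2 .
\]
By Lemma~\ref{decay}, at most $w^{10}$ terms of the last sum are not negligible. By \eqref{weg}, that sum is at most $w^{41}$ with probability $1-o(1)$. As $\eta\le w^{-50}$, the last term tends to $0$ in probability, hence in mean. Let $\bar h$ be the mean of $h_a\mathbf 1_{\rm good}$, computed in the patch. Since $h_a=4\eta\sum_\beta|G_{a\beta}|^2$, stationarity gives
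\begin{equation}\label{mass}
\bar h/m^3=4\pi N\nu\,\eta\,(1+o(1)).
\end{equation}

\smallskip\noindent\emph{Step 4: the profile.}
Let $\theta\ne0$ and $e(x)=e^{i\sqrt\eta\theta\cdot x}$. Then $\mathsf De=\varepsilon e$ with $\varepsilon/m^3=\sigma\eta|\theta|^2(1+o(1))$. Put $z=\bar h/(\bar h+\varepsilon)$. Let $f=e$ on the $\eta$-ports and $f=ze$ on the open orbitals; real and imaginary parts are treated separately.

The boundary layer contributes $o(\eta|\Lambda|)$ to all the forms below. Since $\sqrt\eta R\to0$, so do the edges joining two $\eta$-ports. Hence, by \eqref{sig},
\[
\E\,\cL(f)=\frac{|\Lambda|}{m^3}\big(z^2\varepsilon+(1-z)^2\bar h\big)+o(\eta|\Lambda|)=\frac{|\Lambda|}{m^3}\frac{\bar h\varepsilon}{\bar h+\varepsilon}+o(\eta|\Lambda|).
\]
We claim that $\E L^{-1}(\mathbf 1_T\cL f)=o(\eta|\Lambda|)$. Since $z\varepsilon=(1-z)\bar h$, on $T$ we have
\[
\cL f=z(\cL-h-\bar L)e+z(\bar L-\mathsf D)e-(1-z)(h-\bar h)e+\sum_{\beta\ \eta\text{-port}}p_{\cdot\beta}\big(e(\cdot)-e(\beta)\big).
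\]
We bound the form $L^{-1}$ on each of the four terms.
\begin{itemize}
\item The first gives $\lesssim\delta^2\eta N|\Lambda|$, by Lemma~\ref{form} with $e$ cut off inside the boundary layer.
\item For the second, \eqref{ref} gives $\langle u,(\bar L-\mathsf D)e\rangle=-\varepsilon\langle\tau^{-1}\bar Lu,e\rangle$, and $\|\bar Lu\|^2\le2\bar L(u)$. This yields $C\varepsilon^2|T|$.
\item For the third, finite-range dependence and \eqref{gam} give a mean $\lesssim|T|\,\E h^2\mathbf 1_{\rm good}\le\delta\bar h|T|$.
\item For the fourth, $L(u)\ge\sum h_au_a^2$ gives $C\eta R^2\sum h_a$.
\end{itemize}
This proves the claim, so \eqref{low} gives $\E\cL'(f)=\E\cL(f)+o(\eta|\Lambda|)$. After $T$ is closed, only $\eta$-ports remain away from the boundary. By the Combes--Thomas bound, for the true resolvent,
\[
4\eta^2\sum_x\big(1-\cos(\sqrt\eta\,\theta\cdot x)\big)\E\|G(x,0)\|_\HS^2=\frac1{m^3}\frac{\bar h\varepsilon}{\bar h+\varepsilon}+o(\eta).
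\]
Combined with \eqref{mass} and the Ward identity $\eta\sum_x\E\|G(x,0)\|^2_\HS\to\pi N\nu$, this is \eqref{prof}.

Finally take $f=x_1$ on all ports. Since $\cL(f)$ is a supermartingale, \eqref{sig} gives
\[
2\eta^2\sum_xx_1^2\,\E\|G(x,0)\|_\HS^2\le\sigma_{k+1}+o(1),
\]
uniformly in $E\in I$. The matching lower bound follows from \eqref{prof} and $1-\cos y\le y^2/2$, on letting $\theta\to0$. This proves \eqref{kubo}, which also shows that $D$ is measurable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t1}]
Let $\Pi$ be the spectral resolution of $H$, $\mathsf T$ the trace per orbital, and $J=i[H,x_1]$. The measures
\[
\mu_\theta=\mathsf T\big(\Pi(dE_1)e^{i\theta\cdot x}\Pi(dE_2)e^{-i\theta\cdot x}\big),\qquad \mu=\mathsf T\big(\Pi(dE_1)J\,\Pi(dE_2)J\big)
\]
are finite, positive and symmetric. The marginals of $\mu_\theta$ are $\nu\,dE$. With $\omega=E_1-E_2$, we have $\int\omega^2d\mu_\theta\le C|\theta|^2$. If $F$ is a test function or a resolvent, then
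\begin{align*}
N^{-1}\sum_x(1-\cos\theta\cdot x)\,\E\|F(H)(x,0)\|^2_\HS&=\tfrac12\int|F(E_1)-F(E_2)|^2d\mu_\theta,\\
N^{-1}\sum_xx_1^2\,\E\|F(H)(x,0)\|^2_\HS&=\int\omega^{-2}|F(E_1)-F(E_2)|^2d\mu .
\end{align*}
Let $\chi=\phi^2$ and $\bar\chi=\frac12(\chi(E_1)+\chi(E_2))$. Then
\[
\int\frac{\chi(E)\,dE}{|E_1-E-i\eta|^2|E_2-E-i\eta|^2}=\frac{2\pi\chi_\eta}{\eta(\omega^2+4\eta^2)},
\]
where $\chi_\eta\to\bar\chi$ uniformly. Integrate Theorem~\ref{t2} against $\chi$, with $\eta=y/t$. For every $y>0$, as $t\to\infty$,
\[
\int\frac{\bar\chi\,(t\omega)^2}{(t\omega)^2+4y^2}\,d\mu_{\theta/\sqrt t}\to\int\frac{\chi\nu D|\theta|^2}{D|\theta|^2+2y}\,dE,\qquad
\int\frac{2y\,\bar\chi}{(t\omega)^2+4y^2}\,t\,d\mu\to\int\chi\nu D\,dE .
\]
In the second limit, replacing $\chi_\eta$ by $\bar\chi$ is justified by the same formula with a larger cutoff; pairs $(E_1,E_2)$ away from $\operatorname{supp}\chi$ contribute $O(\eta^2)$.

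These are Stieltjes transforms in the variable $(t\omega)^2$. By the continuity theorem, the distribution of $t\omega$ under $\bar\chi\,d\mu_{\theta/\sqrt t}$ converges to the mixture, with weight $\chi\nu\,dE$, of Cauchy laws of width $D|\theta|^2$. Its distribution under $t\bar\chi\,d\mu$, weighted by $(1+t^2\omega^2)^{-1}$, converges weakly to the equally weighted Lebesgue measure times $\pi^{-1}\int\chi\nu D$. Tightness follows in both cases from $y\to\infty$. For $F=e^{-itE}\phi$,
\[
|F(E_1)-F(E_2)|^2=4\bar\chi\sin^2(t\omega/2)+O(\omega^2).
\]
This gives \eqref{clt}, and \eqref{msd} by cubic symmetry.
\end{proof}

\section{Proof of Proposition \ref{main}}\label{s3}

We use Freedman's inequality for matrix martingales \cite{Tr}, followed by a dyadic decomposition of the variance. It says that a martingale of dimension at most $w^C$, with jumps at most $j$ and predictable quadratic variation of norm $V\le w^C$, has norm at most $\lambda(\sqrt V+j)$ at all times, except with negligible probability. Vectors and complex scalars are covered by self-adjoint dilation.

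Close $Z$ in uniformly random order. When $n$ orbitals remain, advance a clock $s$ by $1/n$; the total time is at most $C\log w$. Sums over steps are written as integrals. Let $Z_s$ be the part of $Z$ still open and $T_s=T'\cup Z_s$. Let $p_s$ and $L_s$ be the current matrices on $T_s$, with $p_s$ extended by zero. Put
\[
\hat\cL_s=\cL+\sum_{c\text{ closed}}\Delta_c,\qquad \hat L_s=(\hat\cL_s)_{TT},\qquad A=L+\mathbf 1_{T'} .
\]
Each $\Delta_c$ is supported on the ports that remain. By induction, the Schur complement of $\hat L_s$ onto $T_s$ is $L_s$.

Let $\kappa=w^{-1.89+\gamma}$ and $\epsilon=w^\gamma\sqrt\kappa$. Stop the process when one of the conditions
\begin{equation}\label{stop}
|\tau_a(s)-\tau_a|\le w^{-0.8},\qquad p_s\le\kappa,\qquad -\epsilon A\le\hat L_s-L\le\epsilon A
\end{equation}
fails. Up to that time $|\xi|\le C$. We show that stopping has negligible probability.

\paragraph{Weights and forms}
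The martingale $S_{aa}$ has jumps at most $C\kappa$ and variance at most $C\kappa\log w$. So the first condition persists.

Let $e_c(f)=\min_y\sum_bp_{cb}(f_b-y)^2$, the sum being over all ports. By \eqref{hyp}, (R1), Lemma~\ref{alg} and the Cauchy--Schwarz inequality,
\begin{equation}\label{noise}
A^{-1}(\mathbf 1_T\Delta_cf)\le C\sum_{a\in T_s}p_{ac}|X_{ca}|^2+Cw^{-2}\Big(\sum_{a\in T_s}|S_{ac}X_{ca}|\Big)^2\le C\kappa\,e_c(f).
\end{equation}
For $f$ supported on $T$ we have $\sum_ce_c(f)\le2L_s(f)\le2\hat L_s(f)\le4A(f)$. Hence $A^{-1/2}(\hat L_s-L)A^{-1/2}$ has jumps at most $C\sqrt\kappa$ and variance at most $C\kappa\log w$. So the third condition persists. Taking Schur complements,
\begin{equation}\label{schur}
-\epsilon A^{T_s}\le L_s-L^{T_s}\le\epsilon A^{T_s},\qquad \|A^{T_s}\|\le3 .
\end{equation}
Once the second condition is checked, this proves (a).

\paragraph{Entries}
Write $\tilde L^{T_s}=\tau+h-q_s$, with the weights of $\bar L$. Expanding in paths shows that $q_s$ is symmetric, substochastic, and $0\le q_s\le\Gamma$. By \eqref{hyp} and \eqref{schur}, $\|p_s-q_s\|\le Cw^{-0.03}$. By (R1),
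\[
\|p_s\mu\|_2\le Cw^{-2\gamma}\|\mu\|_2+Cw^{-(3-\gamma)/2}\|\mu\|_1 .
\]
Since $p_s$ is substochastic, there is $n=n(\gamma)$ such that
\begin{equation}\label{prod}
\|p_{s_1}\cdots p_{s_n}\|_{1\to2}\lesssim w^{-3/2},\qquad \|p_{s_1}\cdots p_{s_{2n}}\|_{1\to\infty}\lesssim w^{-3}.
\end{equation}
Freedman's inequality for $S_{ab}$ gives, entrywise,
\[
p_s\le C\lambda^2\Big(p_0+\int_0^sp_{s'}^2\,ds'+\kappa^2\Big).
\]
Substitute this inequality into itself, one factor at a time. Stop expanding a term when it contains the constant $\kappa^2$, when all its factors are $p_0$, or when it has $2n$ factors. Terms of the first kind have entries at most $\lambda^C\kappa^2$, since their other factors are substochastic. Those of the last kind are covered by \eqref{prod}. Thus
\[
p_s\le\lambda^C\sum_{i<2n}p_0^i+O(w^{-3+C_0\gamma}).
\]
The right-hand side is smaller than $\kappa$. So the second condition in \eqref{stop} persists, and (b) follows.

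\paragraph{Row sums}
Let $u$ be as in (c), so $0\le u\le1$, and put $y_s=L_su$. By \eqref{X},
\[
y_s(a)=y_0(a)+\int_0^s\sum_{c\in Z_{s'}}\frac{p_{s'}(a,c)}{\tau_c}\,y_{s'}(c)\,ds'+M_s(a).
\]
The martingale $M(a)$ has jumps at most $C\sqrt\kappa$ and variance rate at most $C\kappa\sum_c|X_{ca}|^2\le C\kappa$. So $|M|\lesssim\sqrt\kappa$. On $Z$ we have $y_0=0$. On $Z_s$ we have $L^{T_s}u=0$, so \eqref{schur} gives
\[
\|\mathbf 1_{Z_s}y_s\|_2\le C\epsilon A(u)^{1/2}\le C\epsilon|T'|^{1/2}.
\]
Iterate the equation $n$ times and use \eqref{prod}. This yields $|y_s(a)-y_0(a)|\lesssim\sqrt\kappa+w^{-3/2}\epsilon|T'|^{1/2}$, which is (c).

\paragraph{Range}
Assume the additional hypotheses of (d). Partition space into cubes of side $\rho=\ell'w^{\gamma/2}$. Let $p_s^{\rm far}$ be the part of $p_s$ joining cubes that are neither equal nor adjacent. Taking the far part is a linear operation of norm at most $28$ on operators. By (R3) and (W), $q_s^{\rm far}$ is negligible. Hence $\|p_s^{\rm far}\|\le Cw^{-0.03}$.

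Fix a large integer $q$ and put $\omega_{ab}=(1+|a-b|/(10q\rho))^q$. For any $a,b,c$, either $\omega_{ab}\le2\max(\omega_{ac},\omega_{cb})$, or both pairs $ac$ and $cb$ are far and $\omega_{ab}\le2^q\max(\omega_{ac},\omega_{cb})$. With $\circ$ the entrywise product, it follows that
\[
\|\omega\circ p_s^2\|_\HS\le\big(4+2^{q+1}\|p_s^{\rm far}\|\big)\|\omega\circ p_s\|_\HS\le5\|\omega\circ p_s\|_\HS .
\]
Closing $c$ increases $p_{ab}^2$ in mean by at most $C(p_{ab}p_{ac}p_{cb}+p_{ac}^2p_{cb}^2)$. So $\Phi_s=\|\omega\circ p_s\|_\HS^2$ has drift at most $C(1+4^q\kappa)\Phi_s$, with $C$ independent of $q$. Also $\Phi_0\le C|T|$. The final mean of $\Phi$ is therefore at most $w^C$, with $C$ independent of $q$. Taking $q$ large and using Markov's inequality, we get $p'_{ab}\le w^{-A}$ for $|a-b|\ge\ell'w^\gamma$, outside an event of probability $w^{-A}$, for any prescribed $A$.

For $a,b\in Z$, the $\{a,b\}$ block of $\Xi$ is $(\zeta^{-1}-S^{ab})^{-1}$. Here $S^{ab}$ is the corresponding block of the scattering matrix after $Z\setminus\{a,b\}$ is closed. Apply what we have proved to $T'\cup\{a,b\}$. It gives $\|S^{ab}\|\le1-c$, and the required bound on the off-diagonal entry. A union bound proves (d).

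\paragraph{The energy}
Let $T'=\varnothing$. The first inequality in \eqref{low} is Lemma~\ref{alg}. If the process is not stopped, then at its end
\[
\cL'(f)=\hat\cL(f)-\hat L^{-1}(\mathbf 1_T\hat\cL f)\ge\hat\cL(f)-4L^{-1}(\mathbf 1_T\cL f)-4L^{-1}\Big(\mathbf 1_T\sum\Delta_cf\Big).
\]
The stopped martingale $\hat\cL(f)$ has mean $\cL(f)$. By \eqref{noise}, orthogonality, and the supermartingale property of the energy, the last term has mean at most $C\kappa\log w\cdot\cL(f)$. This proves \eqref{low}.\qed

\section{Proof of Proposition \ref{ind}}\label{s4}

We begin with the lemma that removes frozen orbitals. Nothing is assumed about the scattering among them.

\begin{lemma}\label{heal}
Let $T$ be a set of terminals as in Lemma~\ref{form}, and let $B$ be a set of at most $w^{1/200}$ other open orbitals. One can close $B$ and an adaptively chosen set $Z_0\subset T$, obtaining a state, so that the following is likely. We have $|Z_0|\le w^{1.01}$, and $Z_0$ lies within distance $CR$ of $B$. For $a,b\in T\setminus Z_0$:
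\begin{itemize}
\item $S_{ab}$ changes by at most $Cw^{-0.95}$;
\item the squared norm of the change of row $a$, and its initial flux into $B\cup Z_0$, are at most $w^{-0.8}$;
\item both are negligible if $a$ is further than $CR$ from $B$.
\end{itemize}
\end{lemma}

\begin{proof}
We perform a bounded number of rounds, each consisting of two operations. The index $\circ$ denotes all current ports outside $B$.

\emph{Exposure.} Close, in random order, the terminals $a\in T$ with $\|S_{aB}\|^2>w^{-1}$. By unitarity there are at most $|B|w$ of them. Stop if some $p_{ab}$ on $T$ exceeds $w^{-1.85}$, or some weight falls below $\tau_*/4$. By Freedman's inequality:
\begin{itemize}
\item each entry on $T$ changes by $\lesssim w^{-1.85}(|B|w)^{1/2}\le w^{-1.3}$;
\item each row changes by a vector of squared norm $\lesssim w^{-1.85}|B|w$;
\item the vector $S_{aB}$ has variance rate at most $Cw^{-1.85}|B|$, so it changes by at most $w^{-0.9}$.
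\end{itemize}
Thus there is no stop, and afterwards $\|S_{aB}\|^2\le2w^{-1}$ on $T$.

\emph{Partial closing.} Let $z_j$, $j\in B$, be independent and uniform on the circle of radius $\varrho=1-w^{-0.05}$. Realise the phases of $B$ as $\zeta_j=(z_j+\zeta_j')/(1+\bar z_j\zeta_j')$, with new independent uniform phases $\zeta'_j$, and reveal $z$. Closing $B$ with $\zeta$ is the same as closing with $\zeta'$ the symmetric unitary matrix with blocks
\[
S_{\circ\circ}+S_{\circ B}(1-zS_{BB})^{-1}zS_{B\circ},\quad \sqrt{1-\varrho^2}\,S_{\circ B}(1-zS_{BB})^{-1},\quad (S_{BB}-\bar z)(1-zS_{BB})^{-1}.
\]
We replace $S$ by this matrix. As $\|(1-zS_{BB})^{-1}\|\le w^{0.05}$, entries on $T$ change by at most $2w^{-0.95}$ and rows by at most $Cw^{-0.45}$.

Consider the common phase of $z$. The quadratic forms of $(1-zS_{BB})^{-1}$ extend analytically in this phase, with positive real part. Kolmogorov's weak $L^1$ inequality and polarisation give $\mathbb P\{\|(1-zS_{BB})^{-1}\|>y\}\le C|B|^3/y$. So a partial closing multiplies $\E\|S_{\circ B}\|_\HS^{1/2}$ by at most
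\[
C(1-\varrho^2)^{1/4}|B|^{3/2}\le Cw^{-0.005}.
\]
Exposure does not increase it, because $\|S_{\circ B}\|_\HS^2=\cL(\mathbf 1_B)$ is a supermartingale. After boundedly many rounds, $\|S_{\circ B}\|_\HS$ is likely to be below any prescribed power of $w$. Now close $B$. By orthogonality and unitarity, the mean squared Hilbert--Schmidt norm of this last change is at most $\|S_{\circ B}\|_\HS^2$.

It remains to locate $Z_0$. Suppose all operations so far took place within a fixed set $U$ of ports. The entries of $S$ outside $U$ are martingales. So, for $a\notin U$, the mean flux of $a$ into $U$ and the mean squared change of its row are at most a constant times its initial flux into $U$. This is negligible if $a\in T$ is further than $R$ from $U$. By induction, round $i$ exposes only terminals within distance $2iR$ of $B$, and distant rows change negligibly.
\end{proof}

\paragraph{Level zero}
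All orbitals are open, so $\|G\|\le1$ and $G$ decays exponentially. This gives (G1). In $Q_5$, the block $S(x,y)$ equals $s(x-y)O_x^TO_y$, up to $O(\eta)$ and negligible errors.

Let $O$ be Haar, and put $P_{ij}=O_{ij}^2-1/N$. Realise two rows of $O$ by the Gram--Schmidt process from Gaussian vectors. Except with negligible probability,
\[
O_{ij}^2\le N^{-1+o(1)},\qquad (PP^T)_{ii}\le N^{-1+o(1)},\qquad |(PP^T)_{ii'}|\le N^{-3/2+o(1)}\quad(i\ne i').
\]
Hence $\|P\|\le N^{-1/5}$. This gives (G2) and (G3).

\medskip
Now assume the bound on bad cells up to level $k$, the bound on $\sigma_{i+1}/\sigma_i$ for $i<k$, and $\eta\le w^{-50}$. We show that a given cell of level $k+1$ is likely to be good. We work within distance $20R'$ of it, a region containing at most $w^8$ terminals.

\paragraph{Blemishes}
Frozen orbitals come from bad cells of the previous $16$ levels. For $K$ large, a patch therefore contains one with probability at most $w^{-30}$. Otherwise $\sum h_a\le4\eta\sum_\alpha\im G_{\alpha\alpha}$, with at most $w^{10}$ terms on the right. By \eqref{weg} and Markov's inequality, a cell is blemished with probability at most $w^{-20}$.

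By independence, it is likely that the blemished cells of the region are covered by boundedly many cubes of side $CR$. Then every new cell receives a terminal. The same covering holds for the bad cells of level $k-16$. So the number of frozen orbitals now due to be closed is $\lesssim w_{k-16}^3$, which is less than $w^{1/200}$.

\paragraph{Closing the orbitals}
Let $\Lambda$ be a cube of radius $r'$ or $10R'$, concentric with a new cell. Its \emph{boundary layer} has width $w^\gamma R$. Outside this layer, let $T$ be the terminals of good cells, and $B$ the frozen orbitals that are due.

Apply Lemma~\ref{heal} and remove $Z_0$ from $T$. The new terminals are far from $B$, so they are not removed. By Lemma~\ref{decay}(b), the new resolvent is negligible beyond distance $CR$, away from the boundary.

The change of $S$ has rank at most $2w^{1.01}$ and norm at most $2$. Let $d_a$ be the squared norm of the change of row $a$, plus its former flux into $B\cup Z_0$. Then $d_a\le2w^{-0.8}$ and $\sum d_a\le Cw^{1.01}$. For $f$ supported on $T$, the square of the change of $\cL(f)^{1/2}$ is at most
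\begin{equation}\label{chg}
C\sum d_af_a^2\le C\Big(\max d+w^{-2}\sum d\Big)\bar L(f)\le Cw^{-0.8}\bar L(f),
\end{equation}
by (R1). Let $L$ be the restriction to $T$ of the new $\cL$, and keep the former $h$ and $\bar L$. With Lemma~\ref{form} we obtain
\begin{equation}\label{cmp}
|L(f)-\tilde L(f)|\lesssim\delta\tilde L(f),\qquad \tilde L=\bar L_{TT}+h .
\end{equation}
So Proposition~\ref{main} applies, with $T'$ the set of new terminals in $T$. Close $Z=T\setminus T'$, and denote the resulting resolvent by $G_1$.

By \eqref{close}, \eqref{weg} and part (d), for any prescribed $A$ it is likely that $|G_1(\alpha,\beta)|\le w^{-A}$ when $\alpha$ is outside the boundary layer and $|\alpha-\beta|\ge2\ell'w^\gamma$. The resolvent $G_2$ of level $k+1$ differs from $G_1$ only by closings in the boundary layer. Write $G_2=G_1-G_1(V_2-V_1)G_2$ and use \eqref{weg}. This shows that the rows of $G_1$ and $G_2$ in the central half of $\Lambda$ agree to within any prescribed power of $w$.

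For radius $r'$ this proves regularity, and (G1) follows by a union bound. From now on $\Lambda$ is the new patch, and it suffices to check (G2) and (G3) for $G_1$.

\paragraph{Condition (G2)}
The bound on the weights is part (a). New terminals are at mutual distance at least $m'/2\gg R$. So part (b) gives $p'_{ab}\lesssim w^{-3}$, which is less than $w'^{-1.9}$.

For $h'$ we use part (c). Since $|T'|\lesssim w'^3$, its error is $\lesssim w^{-0.12}$. Put $\hat h=L1$. Then
\[
(Lu)_a=\hat h_a+\sum_{b\in T}p_{ab}(1-u_b),\qquad 1-u=(L_{ZZ})^{-1}\hat h\quad\text{on }Z .
\]
Let $a$ be a new terminal in the central half of $\Lambda$, and split $\hat h$ into three parts.

The part within distance $CR$ of the boundary layer contributes negligibly. This follows from (R3) and (W), since $\lambda^2R\ell'/\ell\ll R'$.

The part within distance $CR$ of blemished cells has total mass $\lesssim w^3$, and lies at distance at least $m'w^{-\gamma}/2$ from $a$. By \eqref{cmp}, (R2) and Nash's argument, the entries of $e^{-sL}$ are at most $Cw^{-3}s^{-3/2}+Ce^{-cs}$. By the Carne--Varopoulos bound, at this distance they are negligible until a time $s\gtrsim(m'/\ell)^2\asymp w^{0.2}$. Hence the relevant entries of $L^{-1}$ are $\lesssim w^{-3.1}$, and this part contributes $\lesssim w^{-0.1}$.

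Elsewhere $\hat h\le2w^{-10}$, which contributes at most $Cw^{-2}$. Altogether $h_a'\lesssim w^{-0.1}$, which is less than $\delta'\asymp w^{-0.062}$.

\paragraph{Condition (G3)}
Let $F$ be a unit vector on the new terminals within distance $4R'$ of the centre. Let $\bar L'_\sigma$ be the reference network of level $k+1$ with the old conductivity $\sigma=\sigma_k$ and the old weights of the new terminals. Then
\[
\bar L'_\sigma(F)=\min_\Psi\mathcal Q_\sigma(\Psi),\qquad \mathcal Q_\sigma(\Psi)=\sigma m'\|\nabla\Psi\|_2^2+\sum\tau_a(F_a-\Psi_a)^2 .
\]
The minimiser $\Psi=(\tau-\sigma m'\Delta)^{-1}\tau F$ decays exponentially, on the scale $\ell'$, away from the support of $F$. It satisfies
\[
\|\Psi\|_2+w'\|\nabla\Psi\|_2+w'^2\|\nabla^2\Psi\|_2+w'^{3/2}\|\Psi\|_\infty\le C .
\]
Let $\psi$ be the $C^2$ function on $\mathbb R^3$ with coefficients $\Psi$ in the cubic B-splines of the new cells. On a cell, $\psi-\Psi$ is bounded by the neighbouring values of $C|\nabla\Psi|$. Likewise $m'\nabla\psi-\nabla\Psi$ and $m'^2\nabla^2\psi$ are bounded by those of $C|\nabla^2\Psi|$.

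Put $u=F$ on $T'$, $u=\psi$ on $Z$, and $u=0$ elsewhere. With $\sigma'=\sigma_{k+1}$, we claim that it is likely that, for all $F$,
\begin{equation}\label{two}
|\bar L(u)-\mathcal Q_\sigma(\Psi)|\lesssim w^{-1/2},\qquad |L(u)-\mathcal Q_{\sigma'}(\Psi)|\lesssim w^{-0.15}.
\end{equation}
By \eqref{chg}, we may use the conductances from before Lemma~\ref{heal}. Write $u=\psi\mathbf 1_T+\sum_{a\in T'}(F_a-\psi(a))e_a$.

The vertices near blemishes carry $\sum\psi^2\lesssim w^3w'^{-3}\le w^{-1.6}$, and for the same reason $\sum hu^2\lesssim w^{-1.6}$. The new terminals are separated, so the second summand of $u$ has energy $\sum\tau_a(F_a-\Psi_a)^2+O(1/w')$. The cross term is $\lesssim R/\ell'$. It remains to evaluate the energy of $\psi$. For $\bar L$ it is $\sigma\int|\nabla\psi|^2$ up to the stated error, by \eqref{ref} or, at level zero, by Taylor's formula.

For $L$, Taylor's formula reduces this energy to
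\[
\sum_a\langle\nabla\psi(a),\Sigma_a\nabla\psi(a)\rangle,\qquad \Sigma_a=\tfrac12\sum_bp_{ab}(b-a)^{\otimes2}.
\]
We compute $\Sigma_a$ in the patch of $a$, over terminals $b\in Q_2$, and set it to zero in bad cells. These matrices are bounded by $CR^2$ and have dependence range $100R$. By \eqref{sig} and cubic symmetry, their sum over a new cell has mean $\sigma'm'^3\cdot1$. By Hoeffding's inequality, it is likely that in every new cell the deviation is
\[
\lesssim Nm'^3(R/m')^{3/2}\lesssim Nm'^3w^{-0.15}.
\]
This proves \eqref{two}. Take for $F$ a bump of width $\ell'$ and compare \eqref{two} with \eqref{cmp}. We get $|\sigma'/\sigma-1|\lesssim\delta$, which is the last assertion of the proposition.

Next, $u$ is almost $\bar L$-harmonic off the new terminals. Add one vertex to $T'$ in each new cell that has none, and call the resulting set $T''$. With $\mu=\tau(F-\Psi)$,
\[
\bar L^{T''}(F)\ge2\langle\mu,F\rangle-\langle\mu,(\tau^{-1}+\Gamma)\mu\rangle .
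\]
If $\Gamma$ is replaced by its counterpart at level $k+1$, the right-hand side equals $\bar L'_\sigma(F)$. By \eqref{gam}, the two kernels differ by $O(m'/(N|a-b|^2))$ off the diagonal and by $O(w^{-2})$ on it. Since $\mu$ is negligible beyond distance $5R'$, the replacement costs $\lesssim1/w'$. Together with \eqref{two}, this gives $\bar L(u)-\bar L^{T''}(F)\lesssim w^{-1/2}$. Therefore
\[
|\langle f,\bar Lu\rangle|\lesssim w^{-1/4}\bar L(f)^{1/2}\quad\text{for }f\text{ supported on }Z .
\]
By \eqref{cmp} and the bound on $\sum hu^2$, it follows that $|\langle f,Lu\rangle|\lesssim\delta L(f)^{1/2}$ for such $f$. Hence
\[
0\le L(u)-L^{T'}(F)\lesssim\delta^2 .
\]
Likewise $\Psi$ minimises $\mathcal Q_{\sigma'}$ up to $O((\sigma'/\sigma-1)^2)$. We conclude from \eqref{two} that
\[
|L^{T'}(F)-\bar L'_{\sigma'}(F)|\lesssim\delta^2+w^{-0.15}\le2w^{-0.08}.
\]
By Proposition~\ref{main}(a), passing from $L^{T'}$ to $L'$ and from the old weights to the new ones costs $O(w^{-0.8})$. The total is less than $\delta'\asymp w^{-0.062}$. This proves (G3), and completes the induction.\qed

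\section{Concluding remarks}

\paragraph{The role of the hypotheses}
The Cauchy law makes the scattering matrix an exact martingale. Reality of $H$ makes the network symmetric. The dimension enters through the growth of $w_k$, which makes the corrections to $\sigma_k$ summable. It also enters through the numerical exponents: the new terminals must be further apart than the old range, while the quadratic gain $\delta\mapsto\delta^2$ must outpace the step $w\mapsto w^{1.55}$.

\paragraph{Open questions}
\begin{enumerate}
\item Does Theorem~\ref{t1} hold for the Gaussian potentials of \cite{PSSS}, in the unitary class, or in dimension $d\ge4$? Our proof does not cover these cases.
\item Does it hold down to $g=CN^{-1/2}$? Here $N_0$ depends on $g$.
\item Does \eqref{clt} hold almost surely, and not only after averaging over the disorder?
\end{enumerate}

\end{document}
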